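\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ww}{{\mathbf w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{{\rm i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Instability by blow-up for cubic wave equations]
{Instability by blow-up of all stationary states of cubic wave and
Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35L71; 35B44; 35B35}
\keywords{Nonlinear Klein--Gordon equation, energy-critical wave equation,
excited states, instability by blow-up, complex time}

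\begin{abstract}
We consider focusing cubic wave and Klein--Gordon equations in dimension
$N\leq4$, with or without damping. We show that every nontrivial real
stationary state is unstable by finite time blow-up, whatever its energy,
nodal set or symmetry. This covers all the excited states of the cubic
Klein--Gordon equation in $\R^2$ and $\R^3$ and of the energy-critical wave
equation in $\R^4$. The proof continues the fastest unstable trajectory to
complex time. In the imaginary direction the equation is elliptic, and a
positivity property forces a singularity to occur at a real time.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\footnotesize
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction and main results}

A real scalar field with an attractive quartic self-interaction obeys an
equation of the form
\begin{equation}\label{eq}
\begin{cases}
u_{tt}+2\alpha u_t-\Delta u+V(x)u=u^3 & \text{for $x\in\Omega$},\\
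u=0 & \text{for $x\in\partial\Omega$}.
\end{cases}
\end{equation}
In all that follows $1\leq N\leq4$, the set $\Omega$ is either $\R^N$ or a
smooth bounded domain of $\R^N$, $\alpha\geq0$ is a constant and
$V\in L^\infty(\Omega)$ is real. When $\Omega=\R^N$ we assume that
$\liminf_{|x|\to\infty}V(x)\geq0$. The main examples are the cubic
Klein--Gordon equation
\begin{equation}\label{kg}
u_{tt}-\Delta u+u=u^3,\qquad x\in\R^N,\quad N\leq3,
\end{equation}
its damped version (see~\cite{BRS,CY,IN}), and the energy-critical wave
equation
\begin{equation}\label{cw}
u_{tt}-\Delta u=u^3,\qquad x\in\R^4.
\end{equation}
A \emph{stationary state} is a real weak solution of
\begin{equation}\label{stat}
-\Delta\phi+V\phi=\phi^3
\end{equation}
which belongs to $H^1_0(\Omega)$, or to $\dot H^1(\R^4)$ when $\Omega=\R^4$
and $V=0$. It is called unstable by blow-up, or strongly unstable, if there
are data arbitrarily close to $(\phi,0)$ whose solutions blow up in finite
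time.

For ground states, the nontrivial stationary states of least energy, this
property goes back to Payne and Sattinger~\cite{PS} and to Berestycki and
Cazenave~\cite{BC}. We refer to~\cite{JL,Sh} for general nonlinearities,
to~\cite{DM,KM} for the critical wave equation and to~\cite{GK,NS1,NS2} for
the flow of~\eqref{kg} slightly above the ground state energy. These works
depend on minimality: below the ground state energy, the flow preserves the
sign of a Nehari or virial functional.

Equation~\eqref{kg} with $N=2,3$ and equation~\eqref{cw} have infinitely many
other stationary states, which change sign and need not be radial
(\cite{BL,dPMPP,Di,JK,MPW}). These \emph{excited states} are linearly
unstable, and the construction of local unstable manifolds is classical
(see~\cite{Ke}). This does not tell what a solution does after it has left a
small neighborhood of the state. Unless the state is a minimizer in some
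symmetry class, the variational argument gives no invariant region at its
energy level. Two other classical tools also fail. The eigenfunction method
(see~\cite{Gl}) needs convexity of the nonlinearity, and there is no
comparison principle for~\eqref{kg} or~\eqref{cw}. As far as we know, the
strong instability of excited states in $\R^N$ has remained open, already for
a radial state with one node of~\eqref{kg} in $\R^3$. The closest earlier
results are those of Sternberg~\cite{St} and of Ohta and Todorova~\cite{OT},
which we discuss in Remark~\ref{compare}.

We answer the question for the cubic nonlinearity, with no assumption of
symmetry or nondegeneracy.

\begin{theorem}\label{instab}
Let $\phi\neq0$ be a stationary state of~\eqref{eq}. For every $\eps>0$ there
are real data $(u_0,u_1)$ with
$$
\|u_0-\phi\|_{H^2}+\|u_1\|_{H^1}<\eps
$$
whose solution $u$ has a finite maximal time $T_*>0$, and
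$\|u(t)\|_\infty\to\infty$ as $t\uparrow T_*$. Moreover,
\begin{itemize}
\item[i)] if $N\leq3$, then $\|u(t)\|_{H^1}+\|u_t(t)\|_2\to\infty$ as
$t\uparrow T_*$;
\item[ii)] if $\Omega=\R^4$, then $u\notin L^3((0,T_*),L^6(\R^4))$.
\end{itemize}
\end{theorem}

Solutions are understood as in Lemma~\ref{cauchy} below. Properties i) and
ii) say that $T_*$ is also the blow-up time in the usual energy space theory.

The data of Theorem~\ref{instab} all lie on one trajectory, which we now
describe. The linearized operator
$$
L=-\Delta+V-3\phi^2
$$
has a lowest eigenvalue $-\lambda<0$, with an eigenfunction $Y>0$ such that
$\|Y\|_2=1$ (see Lemma~\ref{spectral}). We define $\sigma>0$ by
$\sigma^2+2\alpha\sigma=\lambda$.

\begin{theorem}\label{branch}
Let $\phi\neq0$ be a stationary state. There exist $\kappa\in\{-1,1\}$,
$T\in\R$ and a real solution $u$ of~\eqref{eq}, with maximal interval
$(-\infty,T)$, such that
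\begin{itemize}
\item[i)] $(u-\phi,u_t)=\kappa e^{\sigma t}(Y,\sigma Y)+O(e^{2\sigma t})$ in
$H^2\times H^1$, as $t\to-\infty$;
\item[ii)] $\kappa u_t>0$ in $(-\infty,T)\times\Omega$;
\item[iii)] $\|u(t)\|_\infty\to\infty$ as $t\uparrow T$;
\item[iv)] $e^{\sigma T}\|Y\|_4^2\leq 12\|\phi\|_\infty+5\sqrt\lambda$.
\end{itemize}
\end{theorem}

Note that ii) holds although the equation has no comparison principle.

For the proof we write the two trajectories tangent to $\pm Y$ as
$\phi+\Psi(\pm e^{\sigma t})$, where $\Psi(z)=zY+\cdots$ is a power series.
On each circle $|z|=r$, equation~\eqref{eq} becomes an elliptic equation in
$N+1$ variables. The imaginary part of $\Psi$ lies in the kernel of a real
Schr\"odinger type operator, and a continuity argument in $r$ shows that it is
always a \emph{first} eigenfunction. This has two consequences. The
eigenfunction is positive, which forces the radius of convergence to be
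finite. The operator is nonnegative, which yields a bound on $\Psi$ away from
the real axis. Hence there is a singularity on the real axis.

Several ingredients are borrowed. The series is an instance of the
parameterization method (see~\cite{CFL}). Complex time was used for nonlinear
heat equations by Masuda~\cite{Ma}, and along fast unstable manifolds by
Stuke~\cite{Stu} and by Fiedler and Stuke~\cite{FS}. The coefficient
inequality in Lemma~\ref{radius} is Rogosinski's inequality for typically real
functions~\cite{Ro}. Testing a stability inequality with powers of the
solution is the method of Crandall and Rabinowitz~\cite{CR} and of
Farina~\cite{Fa}. The point which we believe to be new is that the wave
equation supplies such an inequality in imaginary time
(Proposition~\ref{positive}).

Finally, the instability passes to the travelling waves obtained by Lorentz
transformations.

\begin{theorem}\label{travel}
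Let $\phi\neq0$ be a stationary state of~\eqref{kg}, let $|c|<1$,
$\gamma=(1-c^2)^{-1/2}$ and $\phi_c(t,x)=\phi(\gamma(x_1-ct),x_2,\dots,x_N)$.
Every neighborhood of $(\phi_c(0),\partial_t\phi_c(0))$ in $H^1\times L^2$
contains real data whose solution blows up in finite positive time.
\end{theorem}

Our results are limited to the cubic power. We do not settle the question for
$|u|^{p-1}u$ with $p\neq3$; see Remark~\ref{cubic}.

\vskip18pt
\begin{center}\textbf{Notations.}\end{center}
\begin{enumerate}
\item Function spaces consist of complex valued functions, and $\|\cdot\|_q$
is the $L^q$ norm. For complex $u$, the term $u^3$ is the cube of $u$, not
$|u|^2u$.
\item $X=H^2(\Omega)\cap H^1_0(\Omega)$, $\HH=X\times H^1_0(\Omega)$ and
$\ww=(w,w_t)$.
\item $\ell=\pi/\sigma$ and $\lambda_n=n^2\sigma^2+2\alpha n\sigma$, so that
$\lambda_1=\lambda$.
\item Complex times are written $t=s+\iu y$, and $Q=\Omega\times(0,\ell)$.
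\item $\Delta$ acts in $x$, and $\Delta_{x,y}=\Delta+\partial_y^2$.
\item $K$ stands for a positive constant whose value is allowed to change.
\end{enumerate}

\medskip
\begin{center}\textbf{Organization of the paper.}\end{center}
Section~\ref{sec-cauchy} contains the local theory for complex data and the
construction of $\Psi$. Section~\ref{sec-positive} establishes the positivity
property and the resulting bounds. Theorems~\ref{instab}, \ref{branch}
and~\ref{travel} are proved in Section~\ref{sec-instab}.

\section{The Cauchy problem in complex time}\label{sec-cauchy}

We fix a stationary state $\phi\neq0$. By standard elliptic regularity, which
for $N=4$ starts from the Brezis--Kato theorem~\cite{BK}, we have
$\phi\in W^{1,\infty}(\Omega)$, and $\phi(x)\to0$ as $|x|\to\infty$ if
$\Omega=\R^N$. The operator $L$ is self-adjoint in $L^2(\Omega)$, with domain
$X$.

\begin{lemma}\label{spectral}
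The essential spectrum of $L$ is contained in $[0,\infty)$. The bottom of the
spectrum is a simple isolated eigenvalue $-\lambda<0$, with a continuous
positive eigenfunction $Y$.
\end{lemma}

\begin{proof}
If $\Omega$ is bounded, $L$ has compact resolvent. If $\Omega=\R^N$, the
negative part of $V-3\phi^2$ tends to zero at infinity. This gives the first
assertion. By~\eqref{stat},
$$
\int_\Omega\big(|\nabla\phi|^2+V\phi^2-3\phi^4\big)dx=-2\int_\Omega\phi^4dx<0.
$$
Hence $L$ has negative spectrum. (In the $\dot H^1(\R^4)$ case, approximate
$\phi$ in $\dot H^1$ by test functions.) The remaining assertions are the
usual properties of a first eigenvalue.
\end{proof}

The function $u=\phi+w$ solves~\eqref{eq} if and only if
\begin{equation}\label{eqw}
w_{tt}+2\alpha w_t+Lw=g(w),\qquad g(w)=3\phi w^2+w^3.
\end{equation}

\begin{lemma}\label{cauchy}
For every datum in $\HH$, equation~\eqref{eqw} has a unique maximal solution
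$\ww\in C([0,T_{\max}),\HH)$, in the sense of Duhamel's formula. The following
facts hold.
\begin{enumerate}
\item If $T_{\max}<\infty$, then both $\|\ww(t)\|_\HH$ and $\|w(t)\|_\infty$
are unbounded on $[0,T_{\max})$.
\item The set $\OO$ of data with $T_{\max}>1$ is open in $\HH$, and the map
$\Phi:\OO\to\HH$, $\ww(0)\mapsto\ww(1)$, is holomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=L+\lambda+1$. Then $\HH=D(A)\times D(A^{1/2})$, and the linear part
of~\eqref{eqw} is a bounded perturbation of $w_{tt}+Aw=0$. It therefore
generates a strongly continuous group on $\HH$. Since $N\leq4$, the space $X$
embeds into $W^{1,4}$ and into $L^q$ for $2\leq q<\infty$. Hence $g$ is a
continuous polynomial map from $X$ to $H^1_0$.

On each ball of $\HH$ the Picard iterates converge uniformly, for a time which
depends only on the radius. They are polynomials in the datum, so the local
flow is holomorphic. Composing finitely many local flows gives (2). We also
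obtain that $\|\ww(t)\|_\HH\to\infty$ if $T_{\max}<\infty$. Finally,
$$
\|g(w)\|_{H^1}\leq K(1+\|w\|_\infty^2)\|w\|_{H^1},
$$
and Gronwall's lemma completes the proof of (1).
\end{proof}

We look for a solution of the form $\sum_{n\geq1}e^{n\sigma t}Y_n$. This leads
us to set $Y_1=Y$ and, for $n\geq2$,
\begin{equation}\label{rec}
(L+\lambda_n)Y_n=3\phi\sum_{j+k=n}Y_jY_k+\sum_{j+k+m=n}Y_jY_kY_m,
\end{equation}
where all indices are positive. Since $\lambda_n>\lambda$, this defines real
functions $Y_n\in X$. Let $R\in[0,\infty]$ be the radius of convergence in $X$
of
$$
\Psi(z)=\sum_{n\geq1}z^nY_n,
$$
and let $T=\sigma^{-1}\log R$.

\begin{lemma}\label{series}
We have $R>0$. For $2\leq q<\infty$, the map $\Psi$ is holomorphic from
$\{|z|<R\}$ to $W^{2,q}(\Omega)$. The function $w(t)=\Psi(e^{\sigma t})$
solves~\eqref{eqw} in the half-plane $\Re t<T$. In particular, for each
$y\in\R$, the map $s\mapsto\ww(s+\iu y)$ is a solution on $(-\infty,T)$ in the
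sense of Lemma~\ref{cauchy}.
\end{lemma}

\begin{proof}
By the spectral theorem, the operators $(L+\lambda_n)^{-1}:L^2\to X$ are
bounded uniformly in $n\geq2$. By induction, $\|Y_n\|_{H^2}\leq h_n$, where
$h(z)=\sum_{n\geq1}h_nz^n$ is the formal solution of
$$
h=\|Y\|_{H^2}\,z+K(h^2+h^3).
$$
The implicit function theorem shows that $h$ converges near $0$. Thus $R>0$.

Equation~\eqref{eqw} follows by comparing powers of $z=e^{\sigma t}$, using
$(L+\lambda_1)Y=0$ and~\eqref{rec}. We rewrite it as
$$
(1-\Delta)w=-w_{tt}-2\alpha w_t+(1-V+3\phi^2)w+g(w).
$$
Since $\partial_t=\sigma z\partial_z$, the right-hand side is a holomorphic
function of $z$, for $|z|<R$, with values in $L^2\cap L^q$. The $W^{2,q}$
estimate for $1-\Delta$ gives the stated regularity. Finally, $\ww$ is
holomorphic with values in $\HH$ and $Lw=g(w)-w_{tt}-2\alpha w_t\in H^1_0$.
Hence $\ww$ is a strong solution in $\HH$ along each horizontal line.
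\end{proof}

Taking $q>N$, we see that $\Psi$ is holomorphic with values in the bounded
$C^1$ functions on $\overline\Omega$ with bounded gradient. If $\Omega=\R^N$,
then $\Psi(z)(x)\to0$ as $|x|\to\infty$, locally uniformly in $z$. The
function $w$ has period $2\iu\ell$ and satisfies
$w(\bar t)=\overline{w(t)}$. The lines $y=0$ and $y=\ell$ carry the two real
solutions
\begin{equation}\label{upm}
u_\pm(s)=\phi+\Psi(\pm e^{\sigma s}),\qquad s<T.
\end{equation}

\section{Positivity and a priori bounds}\label{sec-positive}

For a fixed $s<T$ we define on $Q$ the function
$$
U(x,y)=\phi(x)+w(s+\iu y)(x)=a(x,y)+\iu\, b(x,y),
$$
with $a$ and $b$ real. Explicitly,
\begin{equation}\label{fourier}
a=\phi+\sum_{n\geq1}e^{n\sigma s}Y_n\cos(n\sigma y),\qquad
b=\sum_{n\geq1}e^{n\sigma s}Y_n\sin(n\sigma y).
\end{equation}
Both functions are bounded and Lipschitz, and they vanish for
$x\in\partial\Omega$. Since $w_t=-\iu U_y$, we have
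\begin{equation}\label{eqU}
-\Delta_{x,y}U-2\iu\alpha U_y+VU=U^3,
\end{equation}
that is,
\begin{align}
-\Delta_{x,y}a+2\alpha b_y+Va&=a^3-3ab^2,\label{eqa}\\
-\Delta_{x,y}b-2\alpha a_y+Vb&=(3a^2-b^2)b.\label{eqb}
\end{align}
In this section $\nabla$ is the gradient in $(x,y)$, and integrals with no
indicated domain are taken over $Q$. The next result is the key to the paper.

\begin{proposition}\label{positive}
For every $s<T$ we have $b\geq0$ in $Q$ and
\begin{equation}\label{stability}
3\int a^2\xi^2\leq\frac{10}{9}\int|\nabla\xi|^2
+\int\big(b^2+\|V\|_\infty+9\alpha^2\big)\xi^2,
\end{equation}
for all real $\xi\in H^1_0(Q)$.
\end{proposition}

\begin{proof}
We argue in three steps.

\smallskip
\noindent{\bf Step I (a self-adjoint equation for $b$).}
Let $\Lambda$ be the square root of the Dirichlet operator $-\partial_y^2$ on
$(0,\ell)$, so that $\Lambda\sin(n\sigma y)=n\sigma\sin(n\sigma y)$.
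By~\eqref{fourier} we have $-a_y=\Lambda b$. Hence~\eqref{eqb} reads
$H_sb=0$, where
$$
H_s=H+P_s,\qquad H=\Lambda^2+2\alpha\Lambda+L,\qquad P_s=b^2-3a^2+3\phi^2.
$$
These operators are self-adjoint in $L^2(Q)$, with form domain $H^1_0(Q)$. The
series~\eqref{fourier} converges geometrically in $X$, so $b$ belongs to their
domain. Also $b\neq0$, because $Y_1\neq0$. Thus $0$ is an eigenvalue of $H_s$
for every $s<T$.

\smallskip
\noindent{\bf Step II (spectral properties of $H_s$).}
In the sine basis, $H$ is the direct sum of the operators $L+\lambda_n$,
$n\geq1$. By Lemma~\ref{spectral}, the bottom of its spectrum is the simple
isolated eigenvalue $0$, and its essential spectrum is contained in
$[\lambda,\infty)$. The function $P_s$ is bounded and, if $\Omega=\R^N$, tends
to zero as $|x|\to\infty$, uniformly in $y$. It is therefore a relatively
compact perturbation, and the essential spectrum of $H_s$ is also contained in
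$[\lambda,\infty)$.

For $\tau>0$, the Dirichlet heat operators $e^{\tau\Delta}$ and
$e^{-\tau\Lambda^2}$ have positive kernels. By subordination, so does
$e^{-\tau\Lambda}$. Hence $e^{-\tau(\Lambda^2+2\alpha\Lambda-\Delta)}$ is
positivity improving on $L^2(Q)$. By Trotter's formula this property survives
the addition of a bounded potential, so it holds for $e^{-\tau H_s}$. The
Perron--Frobenius theorem \cite[Theorem XIII.44]{RS} then says that, if the
bottom of the spectrum of $H_s$ is an eigenvalue, it is simple and has an
eigenfunction which is positive almost everywhere.

\smallskip
\noindent{\bf Step III (continuity in $s$).}
Let $\mu_1(s)\leq\mu_2(s)$ be the first two min-max values of $H_s$. The map
$s\mapsto P_s$ is continuous into $L^\infty(Q)$ and tends to $0$ as
$s\to-\infty$. Thus $\mu_1$ and $\mu_2$ are continuous, and $\mu_2(s)>0$ for
$s$ near $-\infty$.

If $\mu_2(s)>0$, then the eigenvalue $0$ found in Step I must be $\mu_1(s)$.
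Conversely, if $\mu_1(s)=0$, then $\mu_2(s)>0$ by Step II. Therefore
$$
\{s<T:\mu_1(s)=0\}=\{s<T:\mu_2(s)>0\}.
$$
This set is nonempty, open and closed in $(-\infty,T)$, so it is the whole
interval.

It follows that $H_s\geq0$ and that $b$ has a constant sign. The sign is
positive, because the first sine coefficient of $b$ is $e^{\sigma s}Y$.
Finally, $H_s\geq0$ gives~\eqref{stability}, since
$$
2\alpha\langle\Lambda\xi,\xi\rangle\leq2\alpha\|\xi_y\|_2\|\xi\|_2
\leq\tfrac19\|\nabla\xi\|_2^2+9\alpha^2\|\xi\|_2^2.
$$
\end{proof}

We first draw the consequences of the sign of $b$.

\begin{lemma}\label{radius}
The following facts hold.
\begin{enumerate}
\item $R\|Y\|_4^2\leq12\|\phi\|_\infty+5\sqrt\lambda$. In particular, $T$ is
finite.
\item $\Psi'(z)(x)>0$ for all $z\in(-R,R)$ and $x\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=e^{\sigma s}<R$. Since $b\geq0$ and $|\sin n\theta|\leq n\sin\theta$ on
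$[0,\pi]$, we have
$$
r^n|Y_n(x)|=\frac2\ell\Big|\int_0^\ell b(x,y)\sin(n\sigma y)\,dy\Big|
\leq nrY(x).
$$
We take the scalar product of~\eqref{rec}, for $n=3$, with $Y$. This gives
$$
\|Y\|_4^4=(\lambda_3-\lambda)\int_\Omega Y_3Y\,dx-6\int_\Omega\phi Y^2Y_2\,dx.
$$
Now $\lambda_3-\lambda\leq8\lambda$ and $\int_\Omega Y^3dx\leq\|Y\|_4^2$.
Hence $\rho=r\|Y\|_4^2$ satisfies
$\rho^2\leq24\lambda+12\|\phi\|_\infty\rho$. Letting $r\uparrow R$ we obtain
(1).

For a fixed $x\in\Omega$, the function $z\mapsto\Im\Psi(z)(x)$ is harmonic in
the disc $|z|<R$. It is nonnegative in the upper half-disc and vanishes on the
real diameter. It is not identically zero, because $\Psi'(0)(x)=Y(x)>0$. By
Hopf's lemma, its vertical derivative is positive on the diameter. This
derivative equals $\Psi'(z)(x)$, which proves (2).
\end{proof}

Next we use~\eqref{stability}. This is where the degree and the sign of the
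nonlinearity matter.

\begin{proposition}\label{bound}
Let $0<d\leq\ell/2$. There is a constant $K$, depending only on $d$, $N$,
$\alpha$ and $\|V\|_\infty$, such that
$$
\|\phi+w(s+\iu y)\|_\infty\leq K,\qquad
\text{for all $s<T$ and $d\leq y\leq\ell-d$}.
$$
\end{proposition}

\begin{proof}
In this proof the constants depend only on the quantities listed above. We fix
$s<T$ and a point of $\Omega\times[d,\ell-d]$, and denote by $B_r$ the ball of
$\R^{N+1}$ with radius $r$ centered at this point. Take
$\eta\in C_0^\infty(B_d)$ with $0\leq\eta\leq1$, $\eta=1$ on $B_{d/2}$ and
$|\nabla\eta|\leq K$. Let $\chi=\eta^3$, so that
$\chi+|\nabla\chi|\leq K\eta^2$. We set
\begin{gather*}
I_1=\int a^6\chi^2,\qquad I_2=\int a^2|\nabla a|^2\chi^2,\qquad
I_3=\int a^4b^2\chi^2,\\
I_4=\int b^4\chi^2,\qquad J=\int(1+a^4+b^2)\eta^4.
\end{gather*}
These integrals are finite. The functions $a^3\chi^2$, $a^2\chi$ and $b\chi^2$
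belong to $H^1_0(Q)$, even when $B_d$ meets the lateral boundary of $Q$.

\smallskip
\noindent{\bf Step I (the real part).}
Testing~\eqref{eqa} with $a^3\chi^2$ gives
\begin{align*}
3I_2+3I_3&=I_1-2\int a^3\chi\nabla a\cdot\nabla\chi-\int Va^4\chi^2\\
&\quad+6\alpha\int ba^2a_y\chi^2+4\alpha\int ba^3\chi\chi_y\\
&\leq I_1+I_2+K\int a^2b^2\chi^2+KJ.
\end{align*}
Since $Ka^2b^2\leq a^4b^2+K^2b^2$, we deduce that
\begin{equation}\label{first}
2I_2+2I_3\leq I_1+KJ.
\end{equation}
On the other hand, $\xi=a^2\chi$ satisfies
$|\nabla\xi|^2\leq\frac92a^2|\nabla a|^2\chi^2+9a^4|\nabla\chi|^2$.
Thus~\eqref{stability} yields
\begin{equation}\label{second}
3I_1\leq5I_2+I_3+KJ.
\end{equation}
From~\eqref{first} and~\eqref{second} we get $3I_1\leq\frac52I_1+KJ$, and
therefore
\begin{equation}\label{third}
I_1+I_2+I_3\leq KJ.
\end{equation}

\smallskip
\noindent{\bf Step II (the imaginary part).}
Testing~\eqref{eqb} with $b\chi^2$ gives
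\begin{align*}
\int|\nabla b|^2\chi^2+I_4&=3\int a^2b^2\chi^2
-2\int b\chi\nabla b\cdot\nabla\chi-\int Vb^2\chi^2\\
&\quad-2\alpha\int a\big(b_y\chi^2+2b\chi\chi_y\big).
\end{align*}
The terms on the right which contain $\nabla b$ can be absorbed on the left.
Using $a^2\leq1+a^4$, we obtain $I_4\leq3I_3+KJ$. Together with~\eqref{third}
and H\"older's inequality, this shows that
$$
I_1+I_4\leq KJ\leq K\big(1+I_1^{2/3}+I_4^{1/2}\big).
$$
Hence $I_1+I_4\leq K$. Extending $U$ by zero for $x\notin\Omega$, we have
proved
\begin{equation}\label{integral}
\int_{B_{d/2}}(a^6+b^4)\,dx\,dy\leq K.
\end{equation}

\smallskip
\noindent{\bf Step III (the pointwise bound).}
The gauge transform $Z=e^{\iu\alpha y}U$ removes the first order term
from~\eqref{eqU}:
$$
-\Delta_{x,y}Z=(\alpha^2-V+U^2)Z.
$$
We follow the proof of Kato's inequality. Let
$0\leq\psi\in C_0^\infty(B_{d/2})$ and $m_\delta=(|Z|^2+\delta^2)^{1/2}$. The
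function $\psi\overline Z/m_\delta$ belongs to $H^1_0(Q)$, and
$$
\Re\Big(\nabla Z\cdot\nabla\frac{\psi\overline Z}{m_\delta}\Big)
=\nabla m_\delta\cdot\nabla\psi
+\psi\,\frac{|\nabla Z|^2-|\nabla m_\delta|^2}{m_\delta}
\geq\nabla m_\delta\cdot\nabla\psi.
$$
We use it as a test function, take real parts and let $\delta\to0$. Since
$\Re(U^2)\leq a^2$, we find that
$$
-\Delta_{x,y}|U|\leq\big(\alpha^2+\|V\|_\infty+a^2\big)|U|
\qquad\text{weakly in $B_{d/2}$}.
$$
We recall the local boundedness theorem of De Giorgi and Moser
\cite[Theorem 4.1]{HL}. If $0\leq v\in H^1(B_r)$ satisfies $-\Delta v\leq fv$
in a ball of $\R^n$, with $f\in L^q(B_r)$ and $q>n/2$, then
$\sup_{B_{r/2}}v\leq C\|v\|_{L^2(B_r)}$, where $C$ depends only on $n$, $q$,
$r$ and a bound for $\|f\|_q$. Here $n=N+1\leq5$, so that~\eqref{integral}
allows us to take $q=3$. We conclude that $|U|\leq K$ in $B_{d/4}$.
\end{proof}

\section{Instability by blow-up}\label{sec-instab}

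\begin{proof}[Proof of Theorem~\ref{branch}]
By Lemmas~\ref{series} and~\ref{radius}, $T$ is a real number and iv) holds.
We claim that one of the solutions $u_\pm$ in~\eqref{upm} has maximal time
$T$. Assume, on the contrary, that both extend beyond $T$.

Then $s\mapsto\ww(s+\iu y)$ extends beyond $s=T$ for $y=0$ and $y=\ell$. The
same holds for $0<y<\ell$, by Proposition~\ref{bound} and
Lemma~\ref{cauchy}\,(1). By conjugation and periodicity it holds for all
$y\in\R$. In other words,
$$
\ww(T-1+\iu y)\in\OO,\qquad\text{for all $y\in\R$}.
$$
As $\OO$ is open and $\ww$ is periodic in $y$, there is $\delta\in(0,1)$ such
that $\ww(t-1)\in\OO$ whenever $|\Re t-T|<\delta$. On this strip the function
$$
t\mapsto\Phi(\ww(t-1))
$$
is holomorphic and has period $2\iu\ell$. By uniqueness for the Cauchy
problem, it equals $\ww(t)$ when $\Re t<T$. Its first component therefore
extends $\Psi$ to an $X$-valued holomorphic function on the disc
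$|z|<Re^{\sigma\delta}$. This contradicts the definition of $R$ and proves the
claim.

Let $u(t)=\phi+\Psi(\kappa e^{\sigma t})$ be a branch with maximal time $T$.
Property i) follows from the power series, and ii) from
Lemma~\ref{radius}\,(2). In particular $\kappa(u-\phi)$ is positive and
increasing in $t$, so that $\|u(t)-\phi\|_\infty$ is nondecreasing. This norm
is finite for $t<T$ and it is unbounded by Lemma~\ref{cauchy}\,(1). This
proves iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{instab}]
From now on $u=\phi+w$ denotes the real solution given by
Theorem~\ref{branch}. We take $(u_0,u_1)=(u(t_0),u_t(t_0))$ with $t_0$ close
to $-\infty$, so that $T_*=T-t_0$. Only i) and ii) remain to be proved. We
show that, if $N\leq3$ or $\Omega=\R^4$, then
\begin{equation}\label{strich}
\int_{t_0}^T\|u(t)\|_6^3\,dt=\infty.
\end{equation}

Assume that the integral is finite. The function $v=u_t$ is smooth in $t$ with
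values in $X$, and
$$
v_{tt}-\Delta v=3u^2v-Vv-2\alpha v_t.
$$
For $T-1<t_1<t_2<T$, let
$$
M=\sup_{[t_1,t_2]}\big(\|v\|_{H^1}+\|v_t\|_2\big)+\|v\|_{L^3((t_1,t_2),L^6)}.
$$
We apply the energy inequality. For the last term we use the embedding
$H^1\subset L^6$ if $N\leq3$, and the Strichartz estimate~\cite{GV}
$$
\|v\|_{L^3L^6}\leq K\big(\|\nabla v(t_1)\|_2+\|v_t(t_1)\|_2
+\|v_{tt}-\Delta v\|_{L^1L^2}\big)
$$
if $\Omega=\R^4$. In both cases,
$$
M\leq K\big(\|v(t_1)\|_{H^1}+\|v_t(t_1)\|_2\big)
+K\big(\|u\|_{L^3((t_1,T),L^6)}^2+T-t_1\big)M.
$$
For $t_1$ close to $T$, this bounds $M$ independently of $t_2$. Integrating
$w_t=v$, we see that $w$ is bounded in $H^1\cap L^6$ on $[t_1,T)$. Hence
$Lw=g(w)-v_t-2\alpha v$ is bounded in $L^2$, and $\ww$ is bounded in $\HH$.
This contradicts Lemma~\ref{cauchy}\,(1).

Thus~\eqref{strich} holds, which gives ii). If $N\leq3$, equation~\eqref{eq}
is locally well posed in $H^1_0\times L^2$, for a time which depends only on
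the norm of the datum. By~\eqref{strich}, $u$ cannot be continued beyond $T$
in this space, and i) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{travel}]
We first show that $u$ blows up in a bounded region. Multiply $\ww(T-1)$ by a
smooth cut-off function, equal to $0$ for $|x|\leq\varrho-2$ and to $1$ for
$|x|\geq\varrho-1$. For $\varrho$ large the product is small in $\HH$, so it
belongs to $\OO$. Its solution is bounded on a time interval of length one,
since $H^2\subset L^\infty$. By finite speed of propagation, $u$ is bounded
for $T-1\leq t<T$ and $|x|\geq\varrho$. Hence $u$ is unbounded on
$[T-1,T)\times\{|x|\leq\varrho\}$.

In the coordinates $\tilde t=\gamma(t+cx_1)$, $\tilde x_1=\gamma(x_1+ct)$,
equation~\eqref{kg} is unchanged and $\phi$ becomes $\phi_c$. For $\tau$ close
to $-\infty$, consider
$$
\Sigma=\{t+cx_1=\tau\},\qquad
\Gamma=\{t<T,\ |x|\leq\varrho+T-t,\ t+cx_1\geq\tau\}.
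$$
The set $\Gamma$ is bounded, and $u$ is unbounded on it. On $\Gamma\cap\Sigma$
we have $(1+|c|)t\leq\tau+|c|(\varrho+T)$, and so $t<\tau/2$.

Let $\theta$ be a smooth function, equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. Let $\tilde u$ be the solution of~\eqref{kg}, in the new
coordinates, which has on $\Sigma=\{\tilde t=\gamma\tau\}$ the same Cauchy
data as $\phi+\theta(t-\tau/2)w$. In $H^2\times H^1$, the distance from these
data to those of $\phi_c$ is at most
$$
K\sum_{n\geq1}n^2e^{n\sigma(\tau/2+1)}\|Y_n\|_{H^2},
$$
which tends to $0$ as $\tau\to-\infty$.

Assume that $\tilde u$ exists in $H^1\times L^2$ for all
$\tilde t\geq\gamma\tau$. Since
$\|\tilde u^3\|_{H^1}\leq K\|\tilde u\|_{H^1}^2\|\tilde u\|_{H^2}$, it stays
in $H^2\times H^1$, and so it is bounded on $\Gamma$. Now $\Gamma$ contains
the backward light cone of each of its points, down to $\Sigma$. Uniqueness in
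light cones gives $\tilde u=u$ on $\Gamma$, a contradiction. Thus $\tilde u$
blows up in finite time. The data of $\phi_c$ at time $\gamma\tau$ are a
translate of its data at time $0$, and the theorem follows.
\end{proof}

\begin{remark}\label{sign}
In general the proof does not determine $\kappa$. If $\phi\geq0$,
then~\eqref{rec} gives $Y_n\geq0$ for all $n$. Hence $|\Psi(-r)|\leq\Psi(r)$
for $0<r<R$, and one can take $\kappa=1$. If $\phi$ is odd with respect to a
reflection $\iota$ which preserves $\Omega$ and $V$, then
$u_-=-u_+\circ\iota$, and both branches blow up.
\end{remark}

\begin{remark}\label{cubic}
The assumption $\phi\neq0$ was used only to produce a negative eigenvalue of
$L$. Thus, for~\eqref{eq}, a negative eigenvalue always implies instability by
blow-up. This implication is false for polynomials of degree five with a
positive leading coefficient. Consider
$$
u_{tt}-u_{xx}-2u=-u^3+\delta u^5
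$$
on $(0,\pi)$, with Dirichlet conditions. The linearization at $0$ has the
eigenvalue $-1$. The energy is at least
$\frac12\|u_x\|_2^2-\pi-K\delta\|u_x\|_2^6$, which exceeds $1$ on the sphere
$\|u_x\|_2=3$ if $\delta>0$ is small. Solutions with small data cannot reach
this sphere, so they are global. The example does not concern pure powers
$p\neq3$. It shows that an argument for them has to use more than the degree
and the leading sign of the nonlinearity.
\end{remark}

\begin{remark}\label{compare}
Sternberg~\cite{St} obtains blow-up near higher modes for undamped equations
$u_{tt}-\Delta u=f(u)$ on bounded domains. We have not been able to check
whether her hypotheses include $f(u)=u^3$, and we claim no priority for
Theorem~\ref{instab} when $\Omega$ is bounded, $\alpha=0$ and $V$ is constant.
In $\R^N$, Ohta and Todorova~\cite{OT} prove strong instability for radial
standing waves $e^{\iu\omega t}\phi$ of Klein--Gordon equations without
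assuming that $\phi$ is a ground state. That result concerns one critical
frequency $\omega\neq0$, and does not apply to stationary states.
\end{remark}

\end{document}
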